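\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,thmtools,thm-restate,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ques}{Question}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\T}{\mathsf{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}

\title[The NLS from the Lieb--Liniger model on the optimal time scale]{A Rigorous Derivation of the nonlinear Schr\"odinger equation from the Lieb--Liniger model on the optimal time scale}
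\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ bosons on the line with repulsive delta interaction in the mean-field scaling, started from an arbitrary Schwartz condensate. We prove that the fraction of particles not described by the cubic nonlinear Schr\"odinger equation (NLS) is at most $C\sqrt{1+t}/N$ at time $t$. We also prove that the resulting time scale is sharp: the NLS approximation holds uniformly on $[0,\tau_N]$ if and only if $\tau_N=o(N^2)$. Earlier estimates for this model reach times of order $\log N$. Parts of our argument can be phrased in terms of the bracket of observable hierarchies introduced by Mendelson, Nahmod, Pavlovi\'c, Rosenzweig and Staffilani \cite{MNPRS}.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An effective equation replaces a system with a very large number of degrees of freedom by a single nonlinear partial differential equation. To justify it, one has to identify the limit at each fixed time, and one has to say for how long the approximation lasts. For quantum many-body systems the first task is by now well understood. Much less is known about the second, because the usual stability estimates deteriorate exponentially in time.

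We study this question for the defocusing cubic nonlinear Schr\"odinger equation (NLS) on the line,
\begin{equation}\label{nls}
i\p_t\phi+\p_x^2\phi=2\kappa|\phi|^2\phi,\qquad \phi(0)=\phi_0,\qquad \|\phi_0\|_{L^2}=1,\qquad \kappa>0.
\end{equation}
Its many-body counterpart is the model of Lieb and Liniger \cite{LL},
\begin{equation}\label{LL}
i\p_t\Psi_N=H_N\Psi_N,\qquad H_N=-\sum_{j=1}^N\p_{x_j}^2+\frac{2\kappa}{N-1}\sum_{1\le i<j\le N}\delta(x_i-x_j),\qquad \Psi_N(0)=\phi_0^{\otimes N}.
\end{equation}
Here $H_N$ is defined by its quadratic form on $H^1(\R^N)$. Since $\kappa$ is arbitrary, the normalization of $\phi_0$ is not a smallness condition.

Adami, Bardos, Golse and Teta \cite{ABGT} and Adami, Golse and Teta \cite{AGT} derived \eqref{nls} from approximate delta potentials by means of the BBGKY hierarchy. Ammari and Breteaux \cite{AB} treated the exact delta interaction. These results concern fixed times. The closest result to ours is due to Rosenzweig \cite{R}, who obtained a rate of convergence for \eqref{LL} by the counting method of Pickl \cite{P} and Knowles and Pickl \cite{KP}. His bound is a negative power of $N$ multiplied by a factor exponential in $t$, so it reaches times of order $\log N$. Exponential factors are typical of quantitative mean-field limits; see for instance \cite{RS}. In three dimensions they can be removed when the limiting solution decays at an integrable rate \cite{KP,DL}.

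This last mechanism is not available on the line. The nonlinear potential $|\phi(t)|^2$ decays like $1/t$, so a direct Gr\"onwall argument can at best produce a factor $t^C$, with $C$ depending on the data. Moreover, one does not expect a bound uniform in time. The strength of the correlations in a one-dimensional Bose gas is measured by the ratio of the coupling constant to the particle density. In \eqref{LL} the coupling is of order $1/N$, and the density of the expanding cloud is of order $N/t$. The ratio $t/N^2$ therefore grows. The resulting passage to a strongly correlated Tonks--Girardeau gas has been discussed in the physics literature \cite{OS,JPGB}, but we know of no theorem which locates it, or which shows that the NLS survives until it occurs. This leads to two questions.

\begin{ques}\label{q1}
For which sequences $\tau_N$ does \eqref{nls} approximate \eqref{LL} uniformly on $[0,\tau_N]$?
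\end{ques}

\begin{ques}\label{q2}
Does the NLS retain any predictive power at later times?
\end{ques}

We answer Question~\ref{q1} completely for Schwartz data of any size: the condition is $\tau_N=o(N^2)$. See Theorems~\ref{thm:main} and~\ref{thm:sharp}. For Question~\ref{q2}, we show in Corollary~\ref{cor:density} that the NLS gives the macroscopic density correctly at all times.

Our argument can be compared with the Hamiltonian description of the BBGKY hierarchy in \cite{MNPRS}. There, hierarchies of $k$-particle observables form a Lie algebra whose bracket is a sum over the number $r$ of contracted particles, with weights of order $N^{1-r}$. The term $r=1$ pulls back to the Poisson bracket of the NLS under the factorization map. That paper does not study the dynamics, but two steps of our proof can be phrased in its terms. First, a bracket with a one-particle observable has only the term $r=1$. Hence a classical energy identity holds exactly at finite $N$, provided that the energy differs from the Hamiltonian by a one-particle observable. We find such an energy whose growth is integrable in time. Second, the failure of the NLS can be detected by an observable for which the term $r=2$ dominates. We construct one at the scale of the interparticle distance.

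\begin{remark}
Several ideas are borrowed. We count excitations as in \cite{P,KP}, and we decompose the wave function according to its excited particles as in \cite{LNSS}. Relative energies have long been used to control excitations; see for instance \cite{KP,BS}. The pseudo-conformal law is due to Ginibre and Velo \cite{GV}, and its use around a nonzero background is modeled on Banica and Vega \cite{BV}. Lower bounds through Neumann boxes are standard for the Bose gas \cite{LSY}. Integrability enters only through the classical asymptotics recalled in Theorem~\ref{thm:DZ}. We do not use the Bethe ansatz.
\end{remark}

\section{Statements of main results and blueprint of proofs}\label{sec:statements}

Throughout, $\kappa>0$ and $\phi_0\in\mathcal S(\R)$ are fixed and $N\geq3$. Let $\gamma_N^{(k)}(t)$ be the $k$-particle reduced density matrix of $\Psi_N(t)$, normalized to have trace one, and set
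\[
\alpha_N(t)\coloneqq1-\la\phi(t),\gamma_N^{(1)}(t)\phi(t)\ra .
\]
This is the expected fraction of particles outside the state $\phi(t)$.

\begin{restatable}[Validity of the NLS]{thm}{Main}\label{thm:main}
There is $C=C(\kappa,\phi_0)$ such that, for all $N\geq3$ and $t\geq0$,
\[
\alpha_N(t)\le C\,\frac{\sqrt{1+t}}{N}.
\]
Consequently, for $1\le k\le N$,
\[
\Tr\Bigl|\gamma_N^{(k)}(t)-|\phi(t)^{\otimes k}\ra\la\phi(t)^{\otimes k}|\Bigr|\le 2\sqrt{Ck}\,\frac{(1+t)^{1/4}}{\sqrt N}.
\]
\end{restatable}

\begin{restatable}[The time scale is sharp]{thm}{Sharp}\label{thm:sharp}
Let $\tau_N\geq0$. Then $\sup_{0\le t\le\tau_N}\alpha_N(t)\to0$ as $N\to\infty$ if and only if $\tau_N/N^2\to0$.
\end{restatable}

In particular, the power $1/2$ of $1+t$ in Theorem~\ref{thm:main} cannot be lowered, for any $\phi_0$. Theorem~\ref{thm:sharp} is a statement about the supremum over a time interval. We do not claim a lower bound for $\alpha_N(t)$ at each individual time.

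The limiting profile $\rho_\infty$ in the next statement is given in terms of the reflection coefficient of $\sqrt\kappa\,\phi_0$ by \eqref{rhoinf} below.

\begin{cor}[The density at all times]\label{cor:density}
If $\|f\|_\infty,\|f'\|_\infty\le1$, then
\[
\sup_{t\geq0}\Bigl|\int_\R f\Bigl(\frac{x}{1+t}\Bigr)\bigl(\gamma_N^{(1)}(t;x,x)-|\phi(t,x)|^2\bigr)\,dx\Bigr|\le CN^{-1/3}.
\]
The integral of $f(x/(1+t))$ against $\gamma_N^{(1)}(t;x,x)$ has a limit as $t\to\infty$, which differs from $\int f\rho_\infty$ by at most $CN^{-1/3}$.
\end{cor}

\subsection{The expanding frame}
Put
\[
s\coloneqq1+t,\qquad \ep\coloneqq s^{-1/2},\qquad \Lambda\coloneqq\frac{\sqrt s}{N}=\frac1{N\ep},
\]
and let a dot denote $s\p_s$. Define $\Phi$ and $u$ by
\begin{equation}\label{lens}
\Psi_N(t,x)=s^{-N/2}e^{i|x|^2/4s}\Phi(s,x/s),\qquad \phi(t,x)=s^{-1/2}e^{ix^2/4s}u(s,x/s).
\end{equation}
Write $K=-\p_y^2$ and $\rho=|u|^2$. The equations become
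\begin{equation}\label{eqs}
i\dot\Phi=\cH\Phi,\quad \cH\coloneqq\ep^2\sum_jK_j+\frac{2\kappa}{N-1}\sum_{i<j}\delta(y_i-y_j),\qquad i\dot u=hu,\quad h\coloneqq\ep^2K+2\kappa\rho .
\end{equation}
In this frame the cloud has size of order one. The kinetic and potential energies balance at the length $\ep$, and $1/\Lambda$ is the typical number of particles in an interval of that length.

\subsection{The relative Hamiltonian}
Let $p=|u\ra\la u|$ and $q=1-p$, and set
\[
\xi\coloneqq q_1\Phi,\qquad \alpha\coloneqq\|\xi\|^2=\alpha_N(t).
\]
Let $\T$ denote restriction to the hyperplane $y_1=y_2$, and write $\la O\ra=\la\Phi,O\Phi\ra$. We define
\begin{equation}\label{defR}
\V\coloneqq\|\T\Phi\|^2-2\la\rho(y_1)\ra+\int\rho^2,\qquad R\coloneqq\ep^2\|\p_1\xi\|^2+\kappa\V .
\end{equation}
In the language of \cite{MNPRS}, $R$ is, up to a constant, the pairing of $(\gamma_N^{(1)},\gamma_N^{(2)})$ with an observable $2$-hierarchy whose two-particle component is that of the Hamiltonian. On a factorized state $v^{\otimes N}$ it equals
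\[
\ep^2\|(qv)'\|_2^2+\kappa\bigl\||v|^2-\rho\bigr\|_2^2 .
\]
On a general state it may be negative. We compare it with the nonnegative quantity
\begin{equation}\label{defY}
Y\coloneqq\alpha+\ep^2\|\p_1\xi\|^2+\|\T q_1q_2\Phi\|^2 .
\end{equation}
The proofs rest on two propositions. We write $R_+=\max\{R,0\}$.

\begin{restatable}[Coercivity]{prop}{Coer}\label{prop:coer}
There are $\Lambda_0,\eta_0\in(0,1]$ such that, if $\Lambda\le\Lambda_0$ and $0<\eta\le\eta_0$, then
\[
Y\le C\bigl(R_++\eta^{1/2}\Lambda+\eta^{-3/2}\alpha\bigr).
\]
\end{restatable}

\begin{restatable}[Evolution]{prop}{Evol}\label{prop:evol}
If $\Lambda\le\Lambda_0$ and $0<\eta\le\eta_0$, then
\[
\dot R\le Cs^{-1/8}(Y+\Lambda),\qquad \dot\alpha\le C\eta^{1/4}\alpha+C_\eta(R_++\Lambda).
\]
\end{restatable}

The factor $s^{-1/8}$ is integrable with respect to $ds/s$, and the coefficient of $\alpha$ can be made as small as we wish. The growth of $\alpha$ is therefore dictated by the source term $\Lambda$, whatever the size of the data. This gives Theorem~\ref{thm:main}.

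For Theorem~\ref{thm:sharp}, suppose that $\alpha\to0$ at times of order $N^2$. Proposition~\ref{prop:coer} then forces $Y\to0$, so that the particles would meet at the Poisson rate while carrying no kinetic energy at the interparticle scale. A virial identity shows that this is impossible.

\subsection{Organization of the paper}
Section~\ref{sec:not} collects notation. Section~\ref{sec:pre} contains the differentiation rules and the bounds on $u$. We prove Proposition~\ref{prop:coer} in Section~\ref{sec:coer}. Section~\ref{sec:evol} contains the proofs of Proposition~\ref{prop:evol}, Theorem~\ref{thm:main} and Corollary~\ref{cor:density}. We prove Theorem~\ref{thm:sharp} in Section~\ref{sec:sharp}.

\section{Notation}\label{sec:not}

Constants $C$, and those implicit in $\lesssim$, depend only on $\kappa$ and $\phi_0$, unless a subscript says otherwise. Unlabeled norms are $L^2$ norms, and inner products are linear in the second entry. Commutators with unbounded operators are understood as quadratic forms on $H^1$.

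\begin{center}\small
\begin{tabular}{ll}
\textbf{Symbol}&\textbf{Definition}\\\hline
$M$&$N-1$\\
$O_j$&the one-particle operator $O$ acting on $y_j$\\
$\T_{ij}$, $\T$&restriction to $y_i=y_j$, and $\T_{12}$\\
$\chi_g$, $\chi$&$\int\overline{g(y_1)}\Phi\,dy_1$, and $\chi_u$; thus $\Phi=u\otimes\chi+\xi$\\
$W$&$M^{-1}\sum_{j\geq2}\delta(y_1-y_j)-\rho(y_1)$\\
$\mathcal B_r$&the intervals $[kr,(k+1)r)$, $k\in\mathbb Z$; $r$ is always a power of $2$\\
$P_r$&averaging over the intervals of $\mathcal B_r$\\
$w_r(y,y')$&$r^{-1}\sum_{B\in\mathcal B_r}1_B(y)1_B(y')$, the kernel of $P_r$\\
$U$, $U_r$&$\|\T q_1q_2\Phi\|^2$, and $\la q_1q_2\Phi,w_r(y_1,y_2)q_1q_2\Phi\ra$\\
$\ell=\ell(\eta)$&the power of $2$ in $(\eta\ep/2,\eta\ep]$\\
$|f|_*$&$\|f\|_\infty+\ep\|f'\|_\infty$
\end{tabular}
\end{center}

\section{Preliminaries}\label{sec:pre}

\subsection{Differentiation of observables}
We have $\Psi_N\in C(\R;H^1)$. Differentiating $\|m(x)\Psi_N\|^2$ for bounded Lipschitz truncations $m$ of $|x|$ shows that $t\mapsto\||x|\Psi_N(t)\|$ is finite and locally Lipschitz. Hence $|x|\Psi_N\in C(\R;L^2)$. It follows that $\Phi\in C([1,\infty);H^1)$, and that \eqref{eqs} holds in $H^{-1}$. The solution $\phi$ is smooth in time with values in $\mathcal S(\R)$. Conservation of energy and the same weighted estimate give
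\begin{equation}\label{weight}
\|yu(s)\|\lesssim1 .
\end{equation}

\begin{lemma}\label{lem:diff}
Let $E_N\coloneqq N^{-1}\la\cH\ra=\ep^2\|\p_1\Phi\|^2+\kappa\|\T\Phi\|^2$. Then
\begin{equation}\label{energy}
\dot E_N=-\ep^2\|\p_1\Phi\|^2 .
\end{equation}
If $O(s)$ is a symmetric one-particle operator which is $C^1$ in $s$ as a bounded operator on $H^1(\R)$, then
\begin{equation}\label{heis}
s\frac{d}{ds}\la O_1\ra=\la(DO)_1\ra-4\kappa\Im\la\Phi,WO_1\Phi\ra,\qquad DO\coloneqq\dot O+i[h,O].
\end{equation}
\end{lemma}

\begin{proof}
For $\theta>0$ put $J=(1+\theta\cH)^{-1}$. The bounded operator $\cH J$ commutes with $\cH$, and its derivative is $J\dot\cH J$. Thus $s\frac d{ds}\la\cH J\ra=\la J\Phi,\dot\cH J\Phi\ra$. We integrate in $s$ and let $\theta\to0$. Since $J\to1$ strongly in $H^1$, locally boundedly in $s$, we obtain \eqref{energy}. For \eqref{heis}, note that $\cH-h_1-2\kappa W$ does not involve the first particle.
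\end{proof}

Formula \eqref{heis} is the single contraction bracket of \cite{MNPRS}. It has no remainder.

\subsection{The classical solution}
We use the following result of Deift, Its and Zhou \cite{DIZ}; see also \cite{DZ94} and the introduction of \cite{DZ03}, whose normalization we follow. We only need the modulus of their asymptotic formula.

\begin{thm}\label{thm:DZ}
Let $\psi$ solve $i\p_t\psi+\p_x^2\psi=2|\psi|^2\psi$ with Schwartz data. Its reflection coefficient $\mathfrak r$ is a Schwartz function with $\|\mathfrak r\|_\infty<1$, and $|\mathfrak r|$ is conserved. As $t\to\infty$, uniformly in $x\in\R$,
\[
|\psi(t,x)|=t^{-1/2}\Bigl(-\frac1{4\pi}\log\bigl(1-|\mathfrak r(x/2t)|^2\bigr)\Bigr)^{1/2}+O\bigl(t^{-1}\log t\bigr).
\]
\end{thm}

Applying this to $\psi(s)=\sqrt\kappa\,\phi(s-1)$, we find
\begin{equation}\label{rhoinf}
\|\rho(s)-\rho_\infty\|_\infty\lesssim s^{-1/2}\log(1+s),\qquad \rho_\infty(y)\coloneqq-\frac1{4\pi\kappa}\log\bigl(1-|\mathfrak r(y/2)|^2\bigr)\in\mathcal S(\R).
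\end{equation}
The next lemma says that $u$ varies slowly on the scale $\ep$.

\begin{lemma}\label{lem:u}
For $s\geq1$ and $j=1,2,3$,
\[
\|u\|_\infty\lesssim1,\qquad \ep^j\|\p^ju\|_2\lesssim s^{-3/8},\qquad \ep^j\|\p^ju\|_\infty\lesssim s^{-1/8}.
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{rhoinf}. Put $d=s^{-1/2}\log(1+s)$. Splitting the integral at $|y|=d^{-1/3}$ and using \eqref{weight}, we get $\|\rho-\rho_\infty\|_2^2\lesssim d^{5/3}\lesssim s^{-3/4}$.

\emph{Step 1: the first derivative.} Define
\[
Z(s)\coloneqq\|u'\|^2+\kappa s\int(\rho^2-\rho_\infty^2).
\]
The equation for $u$ gives $\frac{d}{ds}(Z/s)=-s^{-2}\|u'\|^2$. Since $Z/s$ is bounded below, $s^{-2}\|u'\|^2$ is integrable, and so $s^{-1}\|u'\|^2\to0$ along a sequence. Therefore
\[
\frac{Z(s)}s=\int_s^\infty\sigma^{-2}\|u'(\sigma)\|^2\,d\sigma\geq0 .
\]
Next, $\frac{d}{ds}\int\rho_\infty\rho=2s^{-2}\Im\int\rho_\infty'\bar uu'$. By the Cauchy--Schwarz inequality,
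\[
\Bigl|\int\rho_\infty(\rho-\rho_\infty)\Bigr|\lesssim\int_s^\infty\sigma^{-2}\|u'(\sigma)\|\,d\sigma\le s^{-1}Z^{1/2}.
\]
Since
\[
\frac{dZ}{ds}=\kappa\int(\rho^2-\rho_\infty^2)=\kappa\|\rho-\rho_\infty\|^2+2\kappa\int\rho_\infty(\rho-\rho_\infty),
\]
we obtain $|dZ/ds|\lesssim s^{-3/4}+s^{-1}Z^{1/2}$. Hence $dZ/ds\le Z/(8s)+Cs^{-3/4}$, and $Z\lesssim s^{1/4}$. It follows that $\|u'\|^2=Z-s\,dZ/ds\lesssim s^{1/4}$.

\emph{Step 2: higher derivatives.} Let $C_0=6\kappa\sup_s\|u\|_\infty^2$. Fix an integer $k\geq4$ with $(k-1)/2\geq C_0+1$, and set $X=\|\p^ku\|$. Then $\dot X\le2\kappa\|\p^k(|u|^2u)\|$. The terms in which all derivatives fall on one factor contribute at most $C_0X$. By the Gagliardo--Nirenberg inequality applied to $u'$, a term with $m\in\{2,3\}$ differentiated factors contributes at most
\[
C_k\|u'\|^{m-\theta_m}X^{\theta_m},\qquad \theta_m=1-\frac{m-1}{2(k-1)}<1 .
\]
Write $X=s^{(k-1)/2+1/8}\tilde X$ and use $\|u'\|\lesssim s^{1/8}$. We obtain
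\[
\dot{\tilde X}\le-\tilde X+C_k\sum_{m=2}^3s^{-(m-1)/8}\tilde X^{\theta_m},
\]
so $\tilde X$ is bounded. Interpolation gives $\|\p^ju\|\lesssim s^{(j-1)/2+1/8}$ for $1\le j\le4$. The $L^\infty$ bounds follow from $\|f\|_\infty^2\le\|f\|\|f'\|$.
\end{proof}

We record two consequences. First, $|u|_*\lesssim1$ and $\ep\|\rho'\|_\infty\lesssim s^{-1/8}$. Second,
\begin{equation}\label{Ybdd}
Y\lesssim1 .
\end{equation}
Indeed, $E_N(s)\le E_N(1)\lesssim1$ by \eqref{energy}, we have $\|\p_1\xi-\p_1\Phi\|\le\|u'\|$, and $\|\T p_1F\|\le\|u\|_\infty\|F\|$ for every $F\in L^2(\R^N)$.

\section{Coercivity of the relative Hamiltonian}\label{sec:coer}

The time $s$ is fixed in this section.

\subsection{Smearing the delta interaction}
We first show that the delta potential dominates its average over intervals, with an error that does not depend on the number of particles.

\begin{lemma}\label{lem:box}
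There is an absolute constant $C$ such that, for all $n\geq1$, $c,r>0$ and $\Theta\in H^1(\R^n)$,
\[
\sum_j\|\p_j\Theta\|^2+c\sum_{i\neq j}\|\T_{ij}\Theta\|^2\geq c(1-Ccr)\sum_{i\neq j}\la\Theta,w_r(y_i,y_j)\Theta\ra .
\]
\end{lemma}

\begin{proof}
Let $e(n,c)$ be the infimum of the left-hand side over normalized $\Theta\in H^1([0,1]^n)$. Decompose $\R^n$ according to the interval of $\mathcal B_r$ containing each particle, and rescale. This reduces the lemma to the bound
\begin{equation}\label{enc}
e(n,c)\geq c(1-Cc)n(n-1).
\end{equation}
We may assume that $n\geq2$, that $c$ is small, and that $\Theta\geq0$.

\emph{Step 1: $cn$ small.} Consider the vector field
\[
b_j=\sum_{k\neq j}\bigl(1_{\{y_k<y_j\}}-y_j\bigr).
\]
Its normal component vanishes on the boundary of the cube, and $\operatorname{div}b=\sum_{j\neq k}\delta(y_j-y_k)-n(n-1)$. Integration by parts gives
\begin{equation}\label{ibp}
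\|\nabla\Theta\|^2+c\sum_{j\neq k}\|\T_{jk}\Theta\|^2\geq cn(n-1)+\tfrac12\|\nabla\Theta\|^2-2c^2\sum_j\|b_j\Theta\|^2 .
\end{equation}
Under Lebesgue measure and for fixed $y_j$, the function $b_j$ is a sum of independent centered variables, each with values in an interval of length one. Hoeffding's inequality yields $\int e^{b_j^2/n}\le3$. We now use the entropy inequality and the logarithmic Sobolev inequality on the cube, whose constant is independent of the dimension \cite[Chapter 5]{BGL}:
\[
n^{-1}\|b_j\Theta\|^2\le\int\Theta^2\log\Theta^2+\log3\le C\bigl(\|\nabla\Theta\|^2+1\bigr).
\]
The last term in \eqref{ibp} is therefore at least $-Cc^2n^2(\|\nabla\Theta\|^2+1)$. This proves \eqref{enc} when $cn\le c_0$, for a small absolute constant $c_0$.

\emph{Step 2: $cn>c_0$.} Divide $[0,1]$ into $m=\lceil cn/c_0\rceil\le2cn/c_0$ equal intervals. An interval containing $n_i$ particles has energy at least $m^2e(n_i,c/m)$, and Step 1 applies because $cn_i/m\le c_0$. Since $m\sum_in_i(n_i-1)\geq n^2-mn$ whenever $\sum_in_i=n$, we get
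\[
e(n,c)\geq c(1-Cc)(n^2-mn)\geq c(1-Cc)(1-2c/c_0)n^2 .\qedhere
\]
\end{proof}

We apply this to the excited particles. Write $\Phi=\sum_{S\subset\{1,\dots,N\}}u^{\otimes S^c}\otimes\Theta_S$, where the term indexed by $S$ is $\prod_{j\in S}q_j\prod_{j\notin S}p_j\Phi$. By orthogonality and symmetry,
\[
\sum_S\sum_{j\in S}\|\p_j\Theta_S\|^2=N\|\p_1\xi\|^2,\qquad \sum_S\sum_{\substack{i,j\in S\\i\neq j}}\|\T_{ij}\Theta_S\|^2=NMU,
\]
and the analogous sum with $w_r$ equals $NMU_r$. Let $0<\eta\le1$ and $r\le\eta\ep$, and take $c=(\eta\ep^2M)^{-1}$, so that $cr\le2\Lambda$. Lemma~\ref{lem:box} gives
\begin{equation}\label{UUr}
U+\eta\ep^2\|\p_1\xi\|^2\geq(1-C\Lambda)U_r .
\end{equation}
We fix $\Lambda_0\le1$ with $C\Lambda_0\le1/2$, and assume from now on that $\Lambda\le\Lambda_0$. In particular,
\begin{equation}\label{UrY}
U_r\lesssim Y\qquad\text{for all } r\le\ep .
\end{equation}

\subsection{Density fluctuations}
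For a bounded real function $f$, let $f^\circ=f-\int f\rho$. We define three operators acting on the particles $2,\dots,N$:
\[
\nu(f)=\frac1M\sum_{j\geq2}f^\circ(y_j),\qquad Q(f)=\frac1M\sum_{j\geq2}(qf^\circ q)_j,\qquad a(f)=\frac1M\sum_{j\geq2}(pfq)_j .
\]
Since $pf^\circ p=0$, we have $\nu=Q+a+a^*$. For $\M\in\{\nu,Q\}$, set
\[
\|\M\|_r^2\coloneqq r^{-1}\sum_{B\in\mathcal B_r}\|\M(1_B)\Phi\|^2 .
\]

\begin{lemma}\label{lem:fluct}
For $r\le\ep$, we have $\|\nu\|_r^2+\|Q\|_r^2\lesssim Y+(Nr)^{-1}$. Also, $\|\nu(\rho)\Phi\|^2\lesssim\alpha+N^{-1}$.
\end{lemma}

\begin{proof}
By symmetry, $\|a(f)\Phi\|\le\|\int\overline{fu}(y_1)\,\xi\,dy_1\|$. With $g=q(fu)$, the commutator $[a(f),a(f)^*]$ equals $M^{-2}\sum_{j\geq2}(\|g\|^2p-|g\ra\la g|)_j$. Hence
\[
\|a(f)^*\Phi\|^2\le\|a(f)\Phi\|^2+\|fu\|^2/M .
\]
Together with $\|Q(f)\Phi\|\le2\|f\|_\infty\sqrt\alpha$, this proves the last assertion. It also gives
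\[
r^{-1}\sum_{B\in\mathcal B_r}\bigl(\|a(1_B)\Phi\|^2+\|a(1_B)^*\Phi\|^2\bigr)\le2\|u\|_\infty^2\alpha+(Mr)^{-1}.
\]
Finally, expanding the square and separating the diagonal terms,
\[
r^{-1}\sum_{B\in\mathcal B_r}\Bigl\|\frac1M\sum_{j\geq2}(q1_Bq)_j\Phi\Bigr\|^2\le U_r+\frac\alpha{Mr}.
\]
The remaining part of $Q$ contributes at most $r^{-1}\sum_B(\int_B\rho)^2\alpha\le\|\rho\|^2\alpha$. We conclude by \eqref{UrY}.
\end{proof}

We regard $\M\chi_g$ as a measure in $y_1$ with values in $L^2(\R^{N-1})$. If $F\in L^2(\R^N)$ is constant in $y_1$ on each $B\in\mathcal B_r$, with value $F_B\in L^2(\R^{N-1})$, we set
\[
(F,\M\chi_g)\coloneqq\sum_{B\in\mathcal B_r}\la F_B,\M(1_B)\chi_g\ra .
\]
This does not change when the partition is refined. Since $\M(1_B)$ does not act on $y_1$, we have $\|\M(1_B)\chi_g\|\le\|g\|\|\M(1_B)\Phi\|$, and so
\begin{equation}\label{CS}
|(F,\M\chi_g)|\le\|g\|\,\|F\|\,\|\M\|_r .
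\end{equation}
Below, $P_r$ acts in the variable $y_1$.

\begin{lemma}\label{lem:pair}
Let $|f|_*<\infty$, $g\in L^2(\R)$, $F=\bar f(y_1)\xi$ and $\M\in\{\nu,Q\}$. The limit $(F,\M\chi_g)\coloneqq\lim_{r\to0}(P_rF,\M\chi_g)$ exists. For $0<\eta\le1$ and $\ell=\ell(\eta)$,
\begin{align}
|(P_\ell F,\M\chi_g)|&\le\|f\|_\infty\|g\|\sqrt\alpha\,\|\M\|_\ell,\label{low}\\
|(F,\M\chi_g)-(P_\ell F,\M\chi_g)|&\lesssim|f|_*\|g\|\,\eta^{1/2}(Y+\Lambda).\label{high}
\end{align}
Moreover,
\begin{equation}\label{Wpair}
(F,\nu\chi_g)=\la\xi,W(f\otimes\chi_g)\ra,\qquad |\la\xi,W(f\otimes\chi_g)\ra|\lesssim|f|_*\|g\|(Y+\Lambda).
\end{equation}
\end{lemma}

\begin{proof}
The bound \eqref{low} follows from \eqref{CS}. By Poincar\'e's inequality,
\[
\|(P_{r/2}-P_r)F\|\le r\|\p_1F\|\lesssim r\ep^{-1}|f|_*\sqrt Y .
\]
We sum over $r=2^{-k}\ell$, $k\geq0$, using \eqref{CS} at scale $r/2$ and Lemma~\ref{lem:fluct}. The series converges, and its sum is bounded by a constant times
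\[
|f|_*\|g\|\sqrt Y\sum_r\frac r\ep\Bigl(Y+\frac1{Nr}\Bigr)^{1/2}\lesssim|f|_*\|g\|\bigl(\eta Y+\eta^{1/2}\sqrt{Y\Lambda}\bigr).
\]
This proves the existence of the limit and \eqref{high}. For almost every $(y_2,\dots,y_N)$,
\begin{equation}\label{sup}
\sup_{y_1}|F-P_rF|\le\sqrt r\,\|\p_1F\|_{L^2(dy_1)} .
\end{equation}
Thus $P_rF\to F$ in $L^2$ on each hyperplane $y_1=y_j$, which gives the identity in \eqref{Wpair}. The estimate in \eqref{Wpair} follows from \eqref{low}, \eqref{high} and Lemma~\ref{lem:fluct}, with $\eta=1$.
\end{proof}

\subsection{Proof of coercivity}
We now prove the following, together with a bound on the density fluctuations that will be needed in Section~\ref{sec:evol}.

\Coer*

\begin{lemma}\label{lem:nu}
If $\Lambda\le\Lambda_0$ and $0<\eta\le\eta_0$, then $\|\nu\|_{\ell(\eta)}^2\lesssim R_++\eta^{1/2}\alpha+\Lambda/\eta$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:coer} and Lemma~\ref{lem:nu}]
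Define the smeared version of $\V$ by
\[
\V_r\coloneqq r^{-1}\sum_{B\in\mathcal B_r}\la1_B^\circ(y_1)\,\nu(1_B)\ra=\la w_r(y_1,y_2)\ra-2\la(P_r\rho)(y_1)\ra+\int\rho P_r\rho .
\]
Decompose $1_B^\circ=q1_B^\circ q+(q1_Bp+p1_Bq)$ for both particles. By symmetry, the two mixed terms have the same expectation. With $F=\bar u(y_1)\xi$, we obtain the identity
\begin{equation}\label{Vr}
\V_r=U_r+2\Re\bigl(P_rF,(\nu+Q)\chi\bigr)+I_r,
\end{equation}
where
\[
I_r\coloneqq\Bigl\la q_1q_2\Phi,\Bigl(\int\rho P_r\rho-2(P_r\rho)(y_1)\Bigr)q_1q_2\Phi\Bigr\ra .
\]
As $r\to0$, we have $\V_r\to\V$ and $U_r\to U$, since $H^1$ functions vary by $O(\sqrt r)$ across an interval, as in \eqref{sup}. Therefore
\begin{equation}\label{V0}
\V=U+2\Re\bigl(F,(\nu+Q)\chi\bigr)+I_0,
\end{equation}
where $I_0$ is defined with $\rho$ in place of $P_r\rho$. Lemma~\ref{lem:u} gives $|I_0|\lesssim\alpha$ and $|I_0-I_\ell|\lesssim\eta\alpha$.

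By Lemmas~\ref{lem:fluct} and~\ref{lem:pair},
\[
|\V-U|\lesssim\sqrt\alpha\,(Y+\Lambda/\eta)^{1/2}+\eta^{1/2}(Y+\Lambda)+\alpha\lesssim\eta^{1/2}(Y+\Lambda)+\eta^{-3/2}\alpha .
\]
It follows that
\[
\min\{1,\kappa\}(Y-\alpha)\le R+C\eta^{1/2}(Y+\Lambda)+C\eta^{-3/2}\alpha .
\]
For $\eta\le\eta_0$ with $\eta_0$ small, the term $C\eta^{1/2}Y$ can be absorbed. This proves the proposition. Taking $\eta=\eta_0$, we record that
\begin{equation}\label{crude}
Y\lesssim R_++\alpha+\Lambda .
\end{equation}

To prove the lemma, subtract \eqref{V0} from \eqref{Vr} with $r=\ell$. By \eqref{UUr}, \eqref{UrY} and \eqref{Ybdd}, we have $U_\ell-U\le\eta Y+C\Lambda$. Using \eqref{high} for the middle terms, we get
\[
\V_\ell\le\V+C\eta^{1/2}Y+C\Lambda\le R_+/\kappa+C\eta^{1/2}Y+C\Lambda .
\]
On the other hand, expanding the square and using $\sum_B(1_B^\circ)^2\le2$,
\[
\|\nu\|_\ell^2\le\Bigl(1-\frac1M\Bigr)\V_\ell+\frac2{M\ell}.
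\]
Since $(M\ell)^{-1}\lesssim\Lambda/\eta$, the lemma follows from \eqref{crude}.
\end{proof}

\section{Validity of the NLS}\label{sec:evol}

\subsection{The differential inequalities}

\Evol*

\begin{proof}
\emph{Step 1: the depletion.} We have $Dp=Dq=0$. Since $\la p_1\Phi,Wp_1\Phi\ra$ is real, \eqref{heis} and \eqref{Wpair} give
\[
\dot\alpha=4\kappa\Im\la\xi,W(u\otimes\chi)\ra=4\kappa\Im(\bar u\xi,\nu\chi).
\]
By \eqref{low} and \eqref{high},
\[
|\dot\alpha|\lesssim\sqrt\alpha\,\|\nu\|_\ell+\eta^{1/2}(Y+\Lambda)\lesssim\eta^{1/4}\alpha+\eta^{-1/4}\|\nu\|_\ell^2+\eta^{1/2}(Y+\Lambda).
\]
Lemma~\ref{lem:nu} and \eqref{crude} now yield the bound on $\dot\alpha$.

\emph{Step 2: an exact identity for $R$.} Put
\[
L\coloneqq K-qKq=Kp+pKq,\qquad O\coloneqq\ep^2L+2\kappa\rho=h-\ep^2qKq .
\]
The operator $L$ has finite rank and a Schwartz kernel, so \eqref{heis} applies to $O$. By \eqref{defR},
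\[
R=E_N-\la O_1\ra+\kappa\int\rho^2 .
\]
We have $Dh=-\ep^2K+2\kappa\dot\rho$ and $D(\ep^2qKq)=-\ep^2qKq+2\kappa\ep^2q\,i[\rho,K]\,q$. Hence
\[
DO=-\ep^2L+2\kappa\dot\rho-2\kappa\ep^2q\,i[\rho,K]\,q .
\]
Since $\la\Phi,W\rho(y_1)\Phi\ra$ is real, Lemma~\ref{lem:diff} gives
\begin{equation}\label{Rdot}
\dot R=-\ep^2\|\p_1\xi\|^2+2\kappa\ep^2\la\xi,i[\rho,K]_1\xi\ra-2\kappa\la\nu(\dot\rho)\ra+4\kappa\ep^2\Im\la\Phi,WL_1\Phi\ra .
\end{equation}
The last two terms are separately of first order in $\xi$, but their first order parts cancel. To see this, let $g=qKu$, so that $L_1\Phi=(Ku)\otimes\chi+u\otimes\chi_g$. Because $\dot\rho=2\ep^2\Im(\bar uKu)$,
\[
4\kappa\ep^2\Im\la u\otimes\chi,W((Ku)\otimes\chi)\ra=2\kappa\la\chi,\nu(\dot\rho)\chi\ra .
\]
Also, $\la\nu(\dot\rho)\ra=\la\chi,\nu(\dot\rho)\chi\ra+\la\xi,\nu(\dot\rho)\xi\ra$. Thus \eqref{Rdot} becomes
\begin{equation}\label{Rdot2}
\begin{split}
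\dot R={}&-\ep^2\|\p_1\xi\|^2+2\kappa\ep^2\la\xi,i[\rho,K]_1\xi\ra-2\kappa\la\xi,\nu(\dot\rho)\xi\ra\\
&+4\kappa\ep^2\Im\Bigl(\la\xi,W((Ku)\otimes\chi)\ra+\la\xi,W(u\otimes\chi_g)\ra+\la\nu(\rho)\chi,\chi_g\ra\Bigr).
\end{split}
\end{equation}

\emph{Step 3: estimates.} The first term of \eqref{Rdot2} is nonpositive. By Lemma~\ref{lem:u}, the next two are bounded by a constant times
\[
\ep^2\|\rho'\|_\infty\|\xi\|\|\p_1\xi\|+\|\dot\rho\|_\infty\alpha\lesssim s^{-1/8}Y .
\]
The same lemma gives $\ep^2|Ku|_*+\ep^2\|g\|\lesssim s^{-1/8}$. By \eqref{Wpair}, the two terms containing $W$ are $O(s^{-1/8}(Y+\Lambda))$. Finally, $g$ is orthogonal to $u$, so $\|\chi_g\|\le\|g\|\sqrt\alpha$. By Lemma~\ref{lem:fluct}, the last term is bounded by a constant times
\[
\ep^2\|g\|\sqrt\alpha\,(\alpha+N^{-1})^{1/2}\lesssim s^{-1/8}(Y+\Lambda).\qedhere
\]
\end{proof}

\subsection{Conclusion of the proof}

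\Main*

\begin{proof}
Since $\alpha\le1$, we may restrict to the time interval on which $\Lambda\le\Lambda_0$. Fix $\eta\le\eta_0$ such that the coefficient $C\eta^{1/4}$ in Proposition~\ref{prop:evol} is at most $1/4$, and set
\[
G\coloneqq\alpha+4C_\eta R_+ .
\]
This function is locally Lipschitz in $s$. It vanishes at $s=1$, where $\Phi=u^{\otimes N}$. By Proposition~\ref{prop:evol} and \eqref{crude},
\[
\dot G\le\bigl(\tfrac14+Cs^{-1/8}\bigr)G+C\Lambda
\]
almost everywhere. Since $\int_1^\infty s^{-9/8}\,ds<\infty$, Gr\"onwall's inequality gives
\[
G(s)\lesssim\int_1^s\Bigl(\frac s\sigma\Bigr)^{1/4}\frac{\sqrt\sigma}N\,\frac{d\sigma}\sigma\lesssim\frac{\sqrt s}N .
\]
This is the bound on $\alpha_N$. For the second assertion, use $1-\la p_1\cdots p_k\ra\le k\alpha$ and the inequality $\Tr|\gamma-\Pi|\le2(1-\Tr\gamma\Pi)^{1/2}$, valid for a density matrix $\gamma$ and a rank one orthogonal projection $\Pi$.
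\end{proof}

The proof and \eqref{crude} also show that $Y\lesssim\Lambda$ while $\Lambda\le\Lambda_0$. Inserting this in Proposition~\ref{prop:evol} and integrating from $R(1)=0$, we get the improved bound
\begin{equation}\label{Rsmall}
R_+\lesssim s^{-1/8}\Lambda\qquad\text{while }\Lambda\le\Lambda_0 .
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:density}]
The quantity to be estimated is $\la f(y_1)\ra-\int f\rho$. For $s\le N^{2/3}$ it is $O(N^{-1/3})$ by Theorem~\ref{thm:main}. For all $s$, the equation for $\Phi$ and the bound $E_N\lesssim1$ give
\[
\Bigl|\frac d{ds}\la f(y_1)\ra\Bigr|\le2s^{-2}\|\p_1\Phi\|\lesssim s^{-3/2}.
\]
The same bound holds for $\frac{d}{ds}\int f\rho$. Integration from $s=N^{2/3}$ proves the first assertion and the existence of the limit. Finally, $\rho\to\rho_\infty$ in $L^1$ by \eqref{weight} and \eqref{rhoinf}.
\end{proof}

\section{Breakdown of the NLS}\label{sec:sharp}

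\subsection{A virial identity}

\begin{lemma}\label{lem:virial}
Let $A\in C^\infty(\R^N;\R)$ be symmetric, with bounded derivatives of all positive orders. Set $J\coloneqq\Im\la\Phi,\nabla A\cdot\nabla\Phi\ra$. Then
\begin{equation}\label{virial}
\dot J=2\ep^2\la\nabla\Phi,(\nabla^2A)\nabla\Phi\ra+\ep^2\Re\la\Phi,\nabla\Delta A\cdot\nabla\Phi\ra+\frac{\kappa N}2\int_{y_1=y_2}\bigl((\p_1-\p_2)^2A\bigr)|\T\Phi|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $S_\theta$ be the unitary group generated by $\nabla A\cdot\nabla+\frac12\Delta A$, that is, composition with the flow of $\nabla A$ multiplied by the square root of its Jacobian. It is strongly continuous on $H^1$. Since $A$ is symmetric, the flow preserves each hyperplane $y_i=y_j$. A change of variables then shows that $\cH_\theta=S_\theta\cH S_{-\theta}$ is a $C^1$ family of bounded forms on $H^1$. We have
\[
s\frac d{ds}\la\Phi,S_\theta\Phi\ra=i\la\Phi,(\cH-\cH_\theta)S_\theta\Phi\ra .
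\]
We integrate in $s$, subtract the same identity for $\theta=0$, divide by $\theta$ and let $\theta\to0$. This justifies the usual virial computation for $\Phi\in C([1,\infty);H^1)$.

The kinetic energy produces the first two terms of \eqref{virial}. A potential $V$ produces $-\la\nabla A\cdot\nabla V\ra$. Since $(\p_i-\p_j)A$ vanishes on $y_i=y_j$,
\[
-\nabla A\cdot\nabla\delta(y_i-y_j)=\tfrac12\bigl((\p_i-\p_j)^2A\bigr)\delta(y_i-y_j).
\]
Summing over the $NM/2$ pairs gives the last term.
\end{proof}

\subsection{Sharpness of the time scale}

\Sharp*

\begin{proof}
Theorem~\ref{thm:main} shows that $\tau_N=o(N^2)$ is sufficient. Suppose that it is not necessary. Then there is $\lambda>0$, with $\sqrt{2\lambda}\le\Lambda_0$, such that along a subsequence $\alpha\to0$ uniformly on the window
\[
\lambda N^2\le s\le2\lambda N^2 .
\]
On this window, $\Lambda$ and $N\ep$ are bounded above and below. In the rest of the proof, constants may depend on $\lambda$, and all limits are uniform on the window.

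\emph{Step 1: the state is locally uncorrelated.} By \eqref{Rsmall} and Proposition~\ref{prop:coer}, $\limsup Y\le C\eta^{1/2}$ for every $\eta\le\eta_0$. Hence $Y\to0$. Let $\zeta=\int\overline{u(y_1)u(y_2)}\,\Phi\,dy_1dy_2$, so that $\|\zeta\|\to1$ and $\T p_1p_2\Phi=u^2\otimes\zeta$. Using $\ep\|u'\|\to0$ and $\|\T p_1q_2\Phi\|\le\|u\|_\infty\sqrt\alpha$, we find
\begin{equation}\label{flat}
\ep\|\p_1\Phi\|\to0,\qquad \|\T\Phi-u^2\otimes\zeta\|\to0 .
\end{equation}

\emph{Step 2: the observable.} Let $w(z)=\operatorname{sech}z$, and define
\[
n(z)\coloneqq\sum_{j=1}^Nw(z-Ny_j),\qquad A\coloneqq N^{-3}\int_\R\bigl(1-e^{-n(z)}\bigr)\,dz .
\]
Every derivative of $w$ is bounded by a multiple of $w$, and $(1+n)e^{-n}\le1$. Thus $A$ is admissible in Lemma~\ref{lem:virial}, and
\begin{equation}\label{Abounds}
|\p_jA|\lesssim N^{-2},\qquad \|\nabla^2A\|_{\mathrm{op}}\lesssim N^{-1},\qquad |\p_j\Delta A|\lesssim1 .
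\end{equation}
For the Hessian bound we used that, for $v\in\R^N$,
\[
\Bigl|\sum_jw'(z-Ny_j)v_j\Bigr|^2\le n(z)\sum_jw(z-Ny_j)v_j^2 .
\]
On the hyperplane $y_1=y_2=y$ we have $(\p_1-\p_2)n=0$, so
\[
(\p_1-\p_2)^2A=\frac2N\,\Gamma,\qquad \Gamma\coloneqq\int_\R e^{-n(z)}w''(z-Ny)\,dz,\qquad |\Gamma|\lesssim1 .
\]
By \eqref{flat} and \eqref{Abounds}, $|J|\lesssim N^{-1}\|\p_1\Phi\|\to0$. The first two terms on the right of \eqref{virial} are bounded by a constant times $\ep^2\|\p_1\Phi\|^2+N\ep^2\|\p_1\Phi\|$, which also tends to zero. Integrating \eqref{virial} over the window and using \eqref{flat} again, we conclude that
\begin{equation}\label{tozero}
\int_{\lambda N^2}^{2\lambda N^2}\Bigl(\int\Gamma\,\rho(y)^2|\zeta|^2\,dy\,dy_3\cdots dy_N\Bigr)\frac{ds}s\longrightarrow0 .
\end{equation}

\emph{Step 3: the contribution of the colliding pair.} On the hyperplane, $n(z)=2w(z-Ny)+m(z)$, where $m(z)=\sum_{j\geq3}w(z-Ny_j)$. Put $\omega=e^{-2w}w''$. Then
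\[
\omega_0\coloneqq\int\omega=2\int e^{-2w}(w')^2>0 .
\]
A change of variables gives
\[
\int\Gamma\,\rho(y)^2\,dy=\iint e^{-m(Ny)}\,\omega(x)\,\rho(y-x/N)^2\,dx\,dy .
\]
Replacing $\rho(y-x/N)^2$ by $\rho(y)^2$ costs at most $CN^{-1}\|(\rho^2)'\|_1\lesssim\ep\|u'\|$, which tends to zero. The inner integral in \eqref{tozero} therefore equals
\[
\omega_0\int e^{-m(Ny)}\rho(y)^2|\zeta|^2\,dy\,dy_3\cdots dy_N+o(1).
\]
The measure $\rho^2|\zeta|^2$ has mass $\mu=\|\rho\|^2\|\zeta\|^2$, which tends to $\|\rho_\infty\|^2$. This limit is positive because $\int\rho_\infty=1$. For all $y_3,\dots,y_N$,
\[
\int m(Ny)\rho(y)^2\,dy\le\|\rho\|_\infty^2\int w\lesssim1 .
\]
By Jensen's inequality, the inner integral in \eqref{tozero} is at least $\omega_0\,\mu\,e^{-C/\mu}+o(1)$. It is thus bounded below by a positive constant for large $N$, which contradicts \eqref{tozero}.
\end{proof}

\begin{remark}
The constant $\omega_0$ is nonzero because both colliding particles enter the observable $A$. If $A$ depended on only one of them, $\omega_0$ would be replaced by a multiple of $\int e^{-w}(w''-(w')^2)=0$. In the terminology of \cite{MNPRS}, the breakdown is caused by the double contraction, which is the leading term discarded when the $N$-body bracket is replaced by its limit.
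\end{remark}

\begin{thebibliography}{99}

\bibitem{ABGT} R.~Adami, C.~Bardos, F.~Golse, and A.~Teta, \emph{Towards a rigorous derivation of the cubic NLSE in dimension one}, Asymptot. Anal. 40 (2004).

\bibitem{AGT} R.~Adami, F.~Golse, and A.~Teta, \emph{Rigorous derivation of the cubic NLS in dimension one}, J. Stat. Phys. 127 (2007).

\bibitem{AB} Z.~Ammari and S.~Breteaux, \emph{Propagation of chaos for many-boson systems in one dimension with a point pair-interaction}, Asymptot. Anal. 76 (2012).

\bibitem{BGL} D.~Bakry, I.~Gentil, and M.~Ledoux, \emph{Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.

\bibitem{BV} V.~Banica and L.~Vega, \emph{On the Dirac delta as initial condition for nonlinear Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 25 (2008).

\bibitem{BS} C.~Brennecke and B.~Schlein, \emph{Gross--Pitaevskii dynamics for Bose--Einstein condensates}, Anal. PDE 12 (2019).

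\bibitem{DIZ} P.~Deift, A.~Its, and X.~Zhou, \emph{Long-time asymptotics for integrable nonlinear wave equations}, in Important Developments in Soliton Theory, Springer, 1993.

\bibitem{DZ94} P.~Deift and X.~Zhou, \emph{Long-time behavior of the non-focusing nonlinear Schr\"odinger equation: a case study}, Lectures in Mathematical Sciences 5, University of Tokyo, 1994.

\bibitem{DZ03} P.~Deift and X.~Zhou, \emph{Long-time asymptotics for solutions of the NLS equation with initial data in a weighted Sobolev space}, Comm. Pure Appl. Math. 56 (2003).

\bibitem{DL} C.~Dietze and J.~Lee, \emph{Uniform in time convergence to Bose--Einstein condensation for a weakly interacting Bose gas with an external potential}, in Quantum Mathematics II, Springer, 2023.

\bibitem{GV} J.~Ginibre and G.~Velo, \emph{On a class of nonlinear Schr\"odinger equations. II. Scattering theory, general case}, J. Funct. Anal. 32 (1979).

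\bibitem{JPGB} D.~Juki\'c, R.~Pezer, T.~Gasenzer, and H.~Buljan, \emph{Free expansion of a Lieb--Liniger gas: asymptotic form of the wave functions}, Phys. Rev. A 78 (2008).

\bibitem{KP} A.~Knowles and P.~Pickl, \emph{Mean-field dynamics: singular potentials and rate of convergence}, Comm. Math. Phys. 298 (2010).

\bibitem{LNSS} M.~Lewin, P.~T. Nam, S.~Serfaty, and J.~P. Solovej, \emph{Bogoliubov spectrum of interacting Bose gases}, Comm. Pure Appl. Math. 68 (2015).

\bibitem{LL} E.~H. Lieb and W.~Liniger, \emph{Exact analysis of an interacting Bose gas. I}, Phys. Rev. 130 (1963).

\bibitem{LSY} E.~H. Lieb, R.~Seiringer, and J.~Yngvason, \emph{One-dimensional behavior of dilute, trapped Bose gases}, Comm. Math. Phys. 244 (2004).

\bibitem{MNPRS} D.~Mendelson, A.~R. Nahmod, N.~Pavlovi\'c, M.~Rosenzweig, and G.~Staffilani, \emph{A rigorous derivation of the Hamiltonian structure for the nonlinear Schr\"odinger equation}, Adv. Math. 365 (2020).

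\bibitem{OS} P.~\"Ohberg and L.~Santos, \emph{Dynamical transition from a quasi-one-dimensional Bose--Einstein condensate to a Tonks--Girardeau gas}, Phys. Rev. Lett. 89 (2002).

\bibitem{P} P.~Pickl, \emph{A simple derivation of mean field limits for quantum systems}, Lett. Math. Phys. 97 (2011).

\bibitem{RS} I.~Rodnianski and B.~Schlein, \emph{Quantum fluctuations and rate of convergence towards mean field dynamics}, Comm. Math. Phys. 291 (2009).

\bibitem{R} M.~Rosenzweig, \emph{The mean-field limit of the Lieb--Liniger model}, Discrete Contin. Dyn. Syst. 42 (2022).

\end{thebibliography}
\end{document}
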